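\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}\newcommand{\FF}{\mathbb F}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}\newcommand{\cQ}{\mathcal Q}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}\newcommand{\cY}{\mathcal Y}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\Fl}{Fl}\DeclareMathOperator{\rk}{rk}
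\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\ext}{ext}\DeclareMathOperator{\lev}{lev}

\title[Nonvanishing in equivariant quantum $K$-theory]{Nonvanishing in the equivariant quantum $K$-theory of Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Horn's inequalities decide which structure constants of the cohomology ring of a Grassmannian are nonzero. They extend to quantum and to equivariant cohomology, but the saturation property behind them fails in $K$-theory. We determine which structure constants of the equivariant quantum $K$-theory of a Grassmannian are nonzero. The criterion is a linear program that couples two systems of quantum Horn inequalities, one for rows and one for columns. We also obtain criteria for equivariant $K$-theory and for quantum $K$-theory, and we show that all three vanishing problems can be solved in probabilistic polynomial time.
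\end{abstract}

\maketitle

\section{Introduction}
Let $X=\Gr(k,n)$ be the complex Grassmannian, let $l=n-k$, and let $T\subset GL_n$ be the diagonal torus. The Schubert varieties $X^\lambda$ are indexed by partitions in a $k\times l$ rectangle. Their structure sheaves form a basis of the equivariant quantum $K$-theory ring~\cite{BM}, with multiplication
\[
\cO^\lambda\star\cO^\mu=\sum_{\nu,\ d\ge0}N_{\lambda\mu}^{\nu,d}\,q^d\,\cO^\nu .
\]
The coefficients are Laurent polynomials on $T$. Those with $d=0$ are the structure constants of equivariant $K$-theory. The values $\overline N{}_{\lambda\mu}^{\nu,d}$ at the identity of $T$ are the structure constants of quantum $K$-theory. Since $\Gr(k,n)\cong\Gr(l,n)$, we assume throughout that $1\le k\le l$.

The Horn problem asks which structure constants are nonzero. It was solved for cohomology by Klyachko and Knutson--Tao~\cite{Kly,KT}, for quantum cohomology by Belkale~\cite{Bel}, and for equivariant cohomology by Anderson, Richmond, and Yong~\cite{AnRY}. Each solution comes with a saturation theorem. Saturation is false in $K$-theory~\cite[Section~7]{Buch} and in equivariant $K$-theory~\cite{AnRY}. We solve the Horn problem for equivariant quantum $K$-theory by means of a statistic that we call the level index $\lev(\cdot)$ (see Definition~\ref{d:lev}). Below, $\nu[d]$ is the cylindric shift of $\nu$. The containment $\lambda\subseteq\nu[d]$ says that $\lambda$ fits in $\nu$ once its first $d$ rows and columns are deleted.

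\begin{thm}\label{t:main}
Let $\lambda,\mu,\nu$ be partitions in the $k\times l$ rectangle and let $d\ge0$. Then
\[
N_{\lambda\mu}^{\nu,d}\ne0\quad\iff\quad \lambda\subseteq\nu[d],\quad \mu\subseteq\nu[d],\quad\text{and}\quad \lev(\lambda,\mu,\nu[d])\ge n-1 .
\]
\end{thm}

The level index resembles a statistic in Chou's computation of the regularity of skew-symmetric matrix Schubert varieties~\cite{Chou}, which builds on work of Pechenik, Speyer, and Weigandt~\cite{PSW}. Chou measures how far a $K$-class extends beyond its cohomological degree by optimizing \emph{levels}, which are labels that drop along increasing subsequences. The optimum is built by insertions that leave all earlier levels unchanged. By comparison, our levels live on the boundary of a cylindric shape, and the objects we insert are exceptional sheaves.

Theorem~\ref{t:main} comes from a sharper geometric result. In Section~\ref{s:adjoint} we define a smooth projective variety $Y$ with a nef Pl\"ucker class $H$. It compactifies a space of degree $d$ curves through translates of three Schubert varieties. Put $D=kl+nd$.

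\begin{thm}\label{t:adjoint}
The following are equivalent.
\begin{enumerate}
\item The class $K_Y+H$ is effective.
\item A positive multiple of $K_Y+tH$ is effective for some rational $t<1+1/D$.
\item $\lev(\lambda,\mu,\nu[d])\ge n-1$.
\item $\lev(\lambda,\mu,\nu[d])>n-1-1/D$.
\end{enumerate}
\end{thm}

This also settles the non-equivariant problem and constrains the support of a product. Let $X_\nu$ be the opposite Schubert variety of dimension $|\nu|$.

\begin{cor}\label{c:main}
\textup{(a)} We have $\overline N{}_{\lambda\mu}^{\nu,d}\neq0$ if and only if $\lev(\lambda,\mu,\nu[d])\ge n-1$ and general translates of $X^\lambda,X^\mu,X_\nu$ are met by a stable map of genus zero and degree $d$.

\textup{(b)} The shapes $\nu[d]$ with $N_{\lambda\mu}^{\nu,d}\ne0$ form a lower order ideal among the cylindric shapes containing $\lambda$ and $\mu$. Those with $\overline N{}_{\lambda\mu}^{\nu,d}\ne0$ form an order-convex set.
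\end{cor}

We know of no earlier general nonvanishing criterion in equivariant, quantum, or equivariant quantum $K$-theory, short of computing the coefficient or searching the tableaux of a rule such as~\cite{PY}. The signs in quantum $K$-theory were determined in~\cite{BCMP}. The recent extension of Horn's inequalities by Chen, Fan, Xiong, and Yao~\cite{CFXY} concerns cohomology. So do the algorithms of Adve, Robichaux, and Yong~\cite{AdRY}, who raised the vanishing problem for other theories, and of Pak and Robichaux~\cite{PR}. The gap between (3) and (4) in Theorem~\ref{t:adjoint} yields an algorithm in our setting.

\begin{thm}\label{t:alg}
Whether $N_{\lambda\mu}^{\nu,d}=0$, and whether $\overline N{}_{\lambda\mu}^{\nu,d}=0$, can be decided by a bounded-error randomized algorithm in time polynomial in $n+d$.
\end{thm}

Section~\ref{s:back} collects the standard tools. Section~\ref{s:lev} defines the level index. Section~\ref{s:adjoint} relates both the structure constants and the level index to $K_Y+H$. Section~\ref{s:ins} contains the insertion procedure and the proofs of Theorems~\ref{t:main} and~\ref{t:adjoint} and Corollary~\ref{c:main}. Theorem~\ref{t:alg} is proved in Section~\ref{s:alg}.

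\section{Background}\label{s:back}

\subsection*{Cylindric shapes}
Following Postnikov~\cite{Pos}, a \emph{cylindric shape} is a weakly decreasing map $\lambda\colon\ZZ\to\ZZ$ with $\lambda_{i+k}=\lambda_i-l$. A partition in the $k\times l$ rectangle extends uniquely to a cylindric shape. Shapes are ordered entrywise, and we write
\[
\lambda[d]_i=\lambda_{i-d}+d,\qquad \lambda^\vee_i=l-\lambda_{k+1-i}.
\]
Every cylindric shape is $\nu[d]$ for a unique partition $\nu$ in the rectangle and a unique $d\in\ZZ$. The \emph{row positions} and \emph{column positions} of $\lambda$ are
\[
p_i=l+i-\lambda_i,\qquad q_j=l+1-j+\max\{i:\lambda_i\ge j\}.
\]
The $p_i$ increase strictly, the $q_j$ decrease strictly, and together they partition $\ZZ$. We have $p_{i+k}=p_i+n$ and $q_{j+l}=q_j-n$. Also $q_j<p_i$ if and only if $j>\lambda_i$.

\subsection*{Equivariant quantum $K$-theory}
Let $F^+$ and $F^-$ be the standard and opposite flags in $\CC^n$. We define $X^\lambda$ with respect to $F^-$, and $X_\nu$ is the Schubert variety of shape $\nu^\vee$ with respect to $F^+$. Write $\cO_\nu$ for its class. The invariant $I_d(a,b,c)$ is the equivariant Euler characteristic of $\mathrm{ev}_1^*a\cdot \mathrm{ev}_2^*b\cdot \mathrm{ev}_3^*c$ on $\overline M_{0,3}(X,d)$. This space is irreducible with rational singularities. The product $\star$ is determined by
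\[
((a\star b,c))=\sum_dq^dI_d(a,b,c),\qquad\text{where}\quad ((a,b))=\sum_dq^dI_d(a,b,1).
\]
A stable map of genus zero and degree $d$ joins $X^\kappa$ to $X_\nu$ if and only if $\kappa\subseteq\nu[d]$. In that case $I_d(\cO^\kappa,\cO_\nu,1)=1$, and otherwise this invariant is zero~\cite{BM,BCLM}. Hence
\begin{equation}\label{e:sum}
I_d(\cO^\lambda,\cO^\mu,\cO_\nu)=\sum_{c\ge0,\ \kappa[c]\subseteq\nu[d]}N_{\lambda\mu}^{\kappa,c}.
\end{equation}

\subsection*{Parabolic sheaves}
Let $\cH$ be the category of coherent sheaves on the weighted projective line with three points $x_1,x_2,x_3\in\PP^1$ of weight $n$~\cite{GL}. It is noetherian and hereditary, and it has a full exceptional sequence. We write $\hom$ and $\ext$ for the dimensions of $\Hom$ and $\Ext=\Ext^1$, and $\langle M,N\rangle=\hom(M,N)-\ext(M,N)$. Let $\pt\in K_0(\cH)$ be the class of an ordinary point.

We call the torsion-free objects of $\cH$ \emph{bundles}. They are parabolic bundles, which we describe as follows. Let $E$ be a vector bundle of rank $r$ on $\PP^1$ with a complete flag in each fiber $E_{x_s}$. The flag amounts to a chain of lattices $(E_{s,i})_{i\in\ZZ}$ at $x_s$, with $E_{s,r}=E$ and $E_{s,i-r}=E_{s,i}(-x_s)$. Let $p=(p^1,p^2,p^3)$ consist of weakly increasing integer sequences with $p^s_{i+r}=p^s_i+n$. Then $E(p)$ is the bundle whose $z$th lattice at $x_s$ is $E_{s,i}$ for $p^s_i\le z<p^s_{i+1}$. We say that it \emph{jumps} at the $p^s_i$. Every bundle has this form, and $p\le p'$ implies $E(p')\subseteq E(p)$. When all of $p_1^s,\dots,p_r^s$ and $p_1'^s,\dots,p_{r'}'^s$ lie in $[1,n]$,
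\begin{equation}\label{e:euler}
\langle E(p),E'(p')\rangle=rr'+r\deg E'-r'\deg E-\#\{(s,i,j)\in[3]\times[r]\times[r']:p^s_i<p'^s_j\}.
\end{equation}

A \emph{weight} is an additive function $\sigma$ on $K_0(\cH)$, and its \emph{drop} is $\delta=\sigma(\pt)$. The weights of drop $\delta$ are exactly the functions
\begin{equation}\label{e:weight}
\sigma(E(p))=\delta\deg E+\sum_{s=1}^3\sum_{i=1}^rg_s(p^s_i),\qquad\text{where } g_s(z+n)=g_s(z)-\delta .
\end{equation}
For an integer weight the $g_s$ can be chosen integer valued.

We use two standard facts about moduli stacks; see~\cite[Section~3]{GHS} for the argument on a curve, which uses only the vanishing of $\Ext^2$.
\begin{itemize}
\item[(S1)] The stack of objects of class $[M]$ is smooth of pure dimension $-\langle M,M\rangle$. The bundles in it, if any, form an irreducible open substack.
\item[(S2)] The stack of exact sequences $0\to M'\to M\to M''\to0$ is a vector bundle stack of relative dimension $-\langle M'',M'\rangle$ over the stack of pairs $(M',M'')$.
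\end{itemize}

The next lemma is the parabolic form of a theorem of Schofield~\cite{Sch}; compare~\cite{Bel}. We include his argument.

\begin{lem}\label{l:sch}
Let $(V,B)$ be a very general pair of bundles of given classes. Then $\hom(V,B)=\langle M,B\rangle=\langle V,M'\rangle$ for some quotient bundle $M$ of $V$ and some subbundle $M'$ of $B$.
\end{lem}
\begin{proof}
By duality it suffices to find a subbundle $K\subseteq V$ with $\ext(V,B)=-\langle K,B\rangle$. We induct on $\rk V$. If $\Hom(V,B)=0$, take $K=V$. Otherwise let a general map have kernel $K_1$, image $I$, and cokernel $C$. By (S1) and (S2), the stack of maps with these three classes has pure dimension
\[
-\langle V,V\rangle-\langle B,B\rangle+\langle V,B\rangle-\langle K_1,C\rangle .
\]
Near the general map its dimension is $-\langle V,V\rangle-\langle B,B\rangle+\hom(V,B)$. So $\ext(V,B)=-\langle K_1,C\rangle$.

The extensions of bundles of class $[I]$ by bundles of class $[K_1]$ form an irreducible stack, which dominates the stack of bundles of class $[V]$. So $V$ has a subbundle $K'$ of class $[K_1]$ with $(K',B)$ very general. Since $\cH$ is hereditary,
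\[
\ext(V,B)\ge\ext(K',B)\ge\ext(K',C)\ge-\langle K_1,C\rangle=\ext(V,B).
\]
Now apply the induction hypothesis to $K'$.
\end{proof}

\subsection*{Horn data}
A \emph{Horn datum} of size $k$ consists of integers $r\ge1$, $c\ge0$ and $r$-element sets $I^1,I^2,I^3\subseteq[k]$ with the following property. For three general flags in $\CC^k$, the bundle $\cO_{\PP^1}^k$ has a quotient bundle $M$ of rank $r$ and degree $c$ such that the image of the $s$th flag in $M_{x_s}$ grows exactly at the steps in $I^s$. These data index the quantum Horn inequalities, and Belkale's recursion~\cite{Bel} generates them.

Let $\alpha=(\alpha^1,\alpha^2,\alpha^3)$ consist of weakly decreasing maps $\ZZ\to\RR$ with $\alpha^s_{i+k}=\alpha^s_i-\delta$. Its \emph{Horn value} is
\[
h(\alpha)=\min\ \frac1r\Big(c\,\delta+\sum_{s=1}^3\sum_{i\in I^s}\alpha^s_i\Big),
\]
where the minimum runs over Horn data of size $k$. As $\delta\ge0$, only the least $c$ for each $(I^1,I^2,I^3)$ matters. For fixed $\delta$, the function $h$ is therefore piecewise linear, concave, and weakly increasing in each entry.

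\section{Level functions and the level index}\label{s:lev}
This section defines the statistic in Theorem~\ref{t:main} and translates it into the language of weights.

\begin{defn}\label{d:level}
Let $\lambda$ be a cylindric shape and let $m\ge l$ be an integer. A \emph{level function} of period $m$ for $\lambda$ is a pair of weakly decreasing maps $\alpha,\beta\colon\ZZ\to\RR$ such that, for all $i$ and $j$,
\[
\alpha_{i+k}=\alpha_i-(m-k),\qquad\beta_{j+l}=\beta_j-(m-l),\qquad\alpha_i+\beta_{\lambda_i+1}\le\lambda_i+i-1 .
\]
\end{defn}

\begin{rem}
Put $L(p_i)=\alpha_i-i$ and $L(q_j)=j-1-\beta_j$, so that $L(z+n)=L(z)-m$. When $\lambda$ is a partition, $w=q_l\cdots q_1p_1\cdots p_k$ is a permutation, and $L$ drops by at least one at each step of an increasing subsequence of $w$. The levels $L_w$ of~\cite{Chou} form the least positive integer function with this property. Here the Horn inequalities decide which such function is best.
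\end{rem}

\begin{defn}\label{d:lev}
Put $\lambda^1=\lambda$, $\lambda^2=\mu$, and $\lambda^3=\nu[d]^\vee$. A \emph{level triple} $(\alpha,\beta)$ consists of level functions $(\alpha^s,\beta^s)$ for the shapes $\lambda^s$, with a common period $m\in\{l,\dots,n\}$. The \emph{level index} is
\[
\lev(\lambda,\mu,\nu[d])=\sup\big(h(\alpha)+h(\beta)\big),
\]
taken over all level triples. Here $h(\alpha)$ uses Horn data of size $k$, and $h(\beta)$ uses those of size $l$.
\end{defn}

\begin{exa}
In $\Gr(2,4)$ let $\lambda=(1,0)$, $\mu=(2,1)$, $\nu=(1,0)$, and $d=1$, so that $\lambda^3=(0,-1)$. Listing one period of each sequence,
\[
\alpha=\big((1,1),(2,1),(0,-1)\big),\qquad\beta=\big((0,0),(1,1),(0,0)\big)
\]
is a level triple of period $3$ with $h(\alpha)+h(\beta)=2+1=n-1$. This detects the last term of the non-equivariant product $\cO^{(1)}\star\cO^{(2,1)}=\cO^{(2,2)}+q-q\,\cO^{(1)}$.

In $\Gr(2,6)$ let $\lambda=\mu=(2,0)$, $\nu=(4,2)$, and $d=0$. Every level triple satisfies $\alpha^s_1+\beta^s_3\le2$ and $\alpha^s_2+\beta^s_1\le1$. The Horn data of full rank give $\lev\le9/2<5$. This is the vanishing in Buch's counterexample to saturation.
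\end{exa}

Let $p^s$ and $q^s$ be the positions of $\lambda^s$. Let $V=E(p)$, where $E=\cO^k_{\PP^1}$ has very general flags. Let $Q=E'(\tilde q)$, where $E'=\cO_{\PP^1}^l$ has very general flags and $\tilde q^s_i=q^s_{l+1-i}$. The weight that governs our problem is
\begin{equation}\label{e:theta}
\theta(M)=\rk M-\langle V,M\rangle-\langle M,Q\rangle .
\end{equation}
Let $\cO(z)$ be the trivial line bundle with jumps at $z_1,z_2,z_3$. By~\eqref{e:euler} and periodicity,
\[
\langle V,\cO(z)\rangle=k-\sum_s\max\{i:p^s_i<z_s\},\qquad\langle\cO(z),Q\rangle=l-\sum_s\max\{j:q^s_j>z_s\}.
\]
So $\theta+(n-1)\rk$ has drop $l-k$ and is given in~\eqref{e:weight} by the functions
\[
f_s(z)=\max\{i:p^s_i<z\}+\max\{j:q^s_j>z\}.
\]
Note that $f_s(p^s_i)=\lambda^s_i+i-1$.

The quotient bundles of $V$ are described by the Horn data of size $k$. They have underlying degree $c$ and jumps at the $p^s_i$ with $i\in I^s$. Dually, the subbundles of $Q$ are described by the Horn data of size $l$. They have underlying degree $-c$ and jumps at the $q^s_j$ with $j\in I^s$.

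\begin{lem}\label{l:tolevel}
Suppose that $\theta=\sigma+\tau$ for integer weights such that $\sigma\ge0$ on all quotients of $V$, $\tau\ge0$ on all subobjects of $Q$, and $0\le-\tau(\pt)\le k$. Then there is an integer level triple with $h(\alpha)\ge0$ and $h(\beta)\ge n-1$.
\end{lem}
\begin{proof}
Let $m=l-\tau(\pt)$, so that $\sigma$ has drop $m-k$. Let $\sigma$ be given by integer functions $g_s$. Then $\tau+(n-1)\rk$ is given by $g'_s=f_s-g_s$, and $g_s'(z+n)=g_s'(z)+m-l$. Define
\[
\alpha^s_i=g_s(p^s_i),\qquad\beta^s_j=\min_{z\ge q^s_j}g'_s(z).
\]
Postponing the jump of $V$ at $p^s_i$ to $p^s_{i+1}$ gives a subobject whose quotient has weight $\alpha^s_i-\alpha^s_{i+1}$. So $\alpha^s$ is weakly decreasing, and clearly so is $\beta^s$. Both have the required periodicity. For $j=\lambda^s_i+1$ we have $q^s_j<p^s_i$, so $\alpha^s_i+\beta^s_j\le f_s(p^s_i)$. Thus $(\alpha,\beta)$ is a level triple.

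Evaluating $\sigma$ on quotient bundles gives $h(\alpha)\ge0$. Now take a subbundle of $Q$ with Horn datum $(r,c,I^s)$. Postpone each of its jumps $q^s_j$ to the first $z\geq q_j^s$ where $g'_s(z)=\beta^s_j$. This keeps the jumps in weakly increasing order, so it produces a subobject of $Q$. The value of $\tau$ on it is $c(m-l)+\sum_s\sum_{j\in I^s}\beta^s_j-(n-1)r$. Hence $h(\beta)\ge n-1$.
\end{proof}

\begin{lem}\label{l:fromlevel}
Let $(\alpha,\beta)$ be a level triple, and let $a\le h(\alpha)$ and $b\le h(\beta)$. Let $N$ be a positive integer such that $N\alpha,N\beta,Na,Nb$ are integral. Then
\[
N\theta+N(n-1-a-b)\rk=-\langle\cdot,B\rangle-\langle A,\cdot\rangle+\iota ,
\]
where $A,B$ are bundles with $\Hom(V,B)=\Hom(A,Q)=0$, and $\iota$ has drop zero and is given by integer functions that are nonnegative at the row positions $p^s_i$.
\end{lem}
\begin{proof}
Let $g_s(z)=N\alpha^s_i$ for $p^s_i\le z<p^s_{i+1}$, and let $g'_s(z)=N\beta^s_j$ for $q^s_j\le z<q^s_{j-1}$. Let $\sigma+Na\rk$ and $\tau+Nb\rk$ be the weights given by these functions. Then $\sigma\ge0$ on quotient bundles of $V$, and $\tau\ge0$ on subbundles of $Q$. The left side of the claimed identity exceeds $\sigma+\tau$ by the weight given by $Nf_s-g_s-g'_s$. These functions are periodic, and they are nonnegative at the row positions by Definition~\ref{d:level}.

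Suppose $m>k$. By~\eqref{e:euler}, $\sigma=-\langle\cdot,B\rangle$ for a bundle $B$ of rank $N(m-k)$ and suitable degree, with $g_s(z-1)-g_s(z)$ jumps at $z$. For very general $B$, Lemma~\ref{l:sch} gives $\Hom(V,B)=0$. If $m=k$, then $\sigma$ is a nonnegative multiple of $\rk$. In that case we take $B=0$ and add $\sigma$ to $\iota$. The weight $\tau$ is treated in the same way.
\end{proof}

\section{The adjoint bundle}\label{s:adjoint}
We now construct $Y$ and show that the sections of $K_Y+H$ control the structure constants. We then show that level triples produce sections, while certain objects of $\cH$ rule them out.

Let $\Fl$ be the variety of complete flags in $\CC^n$. For $F\in\Fl^3$, let $W_F$ be the bundle defined by $\cO_{\PP^1}^n$ with these three flags and with $i$th jump at $i$. Let $p$ be a triple of weakly increasing sequences with $p^s_{i+k}=p^s_i+n$. Let $\cY(p)$ parametrize a point $F\in\Fl^3$, a flagged vector bundle $E$ of rank $k$ and degree $0$, and an injection $E(p)\to W_F$. This is a bundle of flag varieties over a relative Quot scheme. By (S1) and (S2), it is smooth and projective, and it is empty or of pure dimension
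\begin{equation}\label{e:dim}
\dim\Fl^3+3\tbinom k2-k^2-2kn+\sum_{s}\sum_{i=1}^kp^s_i .
\end{equation}
We write $\pi$ for its projection to $\Fl^3$.

Let $\cY=\cY(p)$, where $p^s$ lists the row positions of $\lambda^s$. This is the relative Quot scheme itself, with universal sequence $0\to\cV\to W\to\cQ\to0$ and with fibers of classes $[V]$ and $[Q]$. Let $\cY^\circ$ be the open set where the quotient is a bundle. It parametrizes $F$ together with a degree $d$ map $\PP^1\to X$ sending $x_1,x_2,x_3$ into the Schubert cells of shapes $\lambda,\mu,\nu^\vee$ for the three flags.

\begin{lem}
The set $\cY^\circ$ is irreducible and dense in $\cY$.
\end{lem}
\begin{proof}
It fibers with irreducible fibers over the irreducible space of degree $d$ maps. The map from $\cY$ to the stack of objects of class $[Q]$ is smooth. In that stack, the objects with a given nonzero torsion class $[R]$ have codimension at least $\langle R,R\rangle-\langle R,Q\rangle$, by (S2). Both $\langle R,R\rangle$ and $-\langle R,Q\rangle$ are nonnegative. The first vanishes only if $[R]$ is a multiple of $\pt$, and then the second is positive.
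\end{proof}

Let $Z=\pi(\cY)$, and fix a very general point of $\cY$. By (S2), its subobject and quotient form a very general pair, so we may call them $V$ and $Q$. Write $W$ for the corresponding $W_F$. Let $Y$ be the component through this point of its fiber over $Z$. By generic smoothness, $Y$ is smooth with tangent space $\Hom(V,Q)$, and $K_Y=K_\cY|_Y$. Also $\dim Y\le D$, since $D$ is the dimension of the space of degree $d$ maps.

Let $H$ be the class of $\det\cV_x^*$, for an ordinary point $x$. It is the pullback of the hyperplane class under the Pl\"ucker map
\begin{equation}\label{e:pl}
\cY\longrightarrow\PP\big(\textstyle\bigwedge^k\CC^n\otimes H^0(\cO_{\PP^1}(d))\big).
\end{equation}
This map is injective on the fibers of $\cY^\circ\to Z$. So $H$ is nef, and it is big on the general fiber.

Let $D_{s,i}$ be the zero scheme of the map of line bundles
\[
E_{s,i}/E_{s,i-1}\longrightarrow W_{s,p^s_i}/W_{s,p^s_i-1}.
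\]
It misses $\cY^\circ$, so it is an effective divisor. Up to a pullback from $\Fl^3$, we have $H\sim\sum_{i=1}^kD_{s,i}$.

The next proof follows Brion's use of vanishing theorems~\cite{Bri}. Quot schemes were used to compute quantum $K$-invariants by Sinha and Zhang~\cite{SZ}.

\begin{prop}\label{p:N}
\textup{(a)} $N_{\lambda\mu}^{\nu,d}\ne0$ if and only if $K_Y+H$ is effective and $\lambda,\mu\subseteq\nu[d]$.

\textup{(b)} $\overline N{}_{\lambda\mu}^{\nu,d}\ne0$ if and only if $K_Y+H$ is effective and $Z=\Fl^3$.
\end{prop}
\begin{proof}
Let $o=(F^-,F^-,F^+)$. Keep $p^1,p^2$ fixed, and let the third sequence be a variable $u$. Let $J(u)$ be the restriction to $o$ of the equivariant class $\pi_*[\cO_{\cY(p^1,p^2,u)}]$. Let $u^{\kappa,c}$ list the row positions of $\kappa[c]^\vee$. We claim that
\begin{equation}\label{e:J}
J(u)=\sum_{c\ge0,\ u^{\kappa,c}\le u}N_{\lambda\mu}^{\kappa,c}.
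\end{equation}

First let $u$ be strictly increasing, say $u=u^{\nu,d}$. If $d<0$, both sides vanish. Otherwise let $\cK\subseteq\overline M_{0,3}(X,d)\times\Fl^3$ be defined by the three Schubert conditions. It is locally trivial over $\overline M_{0,3}(X,d)$, with fiber a product of Schubert varieties. So it has rational singularities. It is equivariantly birational to $\cY$ over $\Fl^3$, so the two structure sheaves have the same pushforward. Hence $J(u)=I_d(\cO^\lambda,\cO^\mu,\cO_\nu)$, and~\eqref{e:J} is~\eqref{e:sum}.

If $u$ is not strictly increasing, choose $i$ with $u_{i-1}<u_i=u_{i+1}$. Let $u'$ be obtained by lowering $u_i$ and its periodic translates by one. Forgetting $E_{3,i}$ makes $\cY(p^1,p^2,u)$ a $\PP^1$-bundle. By~\eqref{e:dim}, $\cY(p^1,p^2,u')$ is a divisor in it, and this divisor has degree one on the fibers. So $J(u')=J(u)$. The sequences $u$ and $u'$ have the same strictly increasing minorants, so the right side of~\eqref{e:J} is also unchanged. Such minorants exist, so repeating the step reaches a strictly increasing sequence. This proves~\eqref{e:J}.

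For $S\subseteq[k]$, the scheme $\bigcap_{i\in S}D_{3,i}$ is obtained from $\cY$ by lowering $p^3_i$ for $i\in S$. It has codimension $|S|$ or is empty. Expanding $\prod_i(1-[\cO_{D_{3,i}}])$ and using~\eqref{e:J} gives
\[
\pi_*\Big[\cO_\cY\Big(-\sum_iD_{3,i}\Big)\Big]\Big|_o=\sum_{S\subseteq[k]}(-1)^{|S|}J(p^3-1_S)=N_{\lambda\mu}^{\nu,d}.
\]
Let $\cE=\pi_*\cO(K_\cY+H)$. The higher direct images vanish by the relative Kawamata--Viehweg theorem. By Grothendieck duality, $N_{\lambda\mu}^{\nu,d}$ is the dual of $[\cE]|_o$, up to a sign and a character. The sheaf $\cE$ is torsion-free on the irreducible variety $Z$. So its support is $Z$ if $K_Y+H$ is effective, and is empty otherwise. Since $\overline N{}_{\lambda\mu}^{\nu,d}$ is, up to sign, the rank of $\cE$ on $\Fl^3$, we obtain (b).

For (a), note that $\{F^-\}\times\Fl\times\{F^+\}$ is a slice for the action of $GL_n$, and that $\cE$ is equivariant. On the affine cell of this slice centered at $o$, the sheaf $\cE$ is a finitely generated module over a positively multigraded polynomial ring. The class $[\cE]|_o$ is the numerator of its Hilbert series. It is therefore nonzero exactly when $o$ lies in the support of $\cE$.

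Finally, $Z$ is also the image of $\cK$. So $o\in Z$ if and only if a stable map of degree $d$ meets $X^\lambda$, $X^\mu$, and $X_\nu$. This forces $\lambda,\mu\subseteq\nu[d]$. The converse holds because $X^\lambda\cap X^\mu=X^{\lambda\cup\mu}$.
\end{proof}

The sections below are determinantal semi-invariants, as in the proof of saturation by Derksen and Weyman~\cite{DW}.

\begin{lem}\label{l:section}
In the setting of Lemma~\ref{l:fromlevel}, the class $N\big(K_Y+(n-a-b)H\big)$ is effective.
\end{lem}
\begin{proof}
Write $[\cV]=\sum_i[M_i]\otimes\eta_i$ in $K_0(\cH)\otimes K_0(Y)$. For an integer weight $\sigma$, put $\cL(\sigma)=-\sum_i\sigma(M_i)\det\eta_i\in\operatorname{Pic}Y$. Then $\cL(\rk)=H$. Since $W$ is constant on $Y$,
\[
K_Y=-\det\RHom(\cV,\cQ)=\cL(\theta-\rk).
\]
By Lemma~\ref{l:fromlevel}, the class in question is
\[
-\det\RHom(\cV,B)-\det\RHom(A,\cQ)+\cL(\iota).
\]
The last term is a nonnegative combination of the divisors $D_{s,i}|_Y$.

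The complex $\RHom(\cV,B)$ is perfect of amplitude $[0,1]$ on $Y$, and $\Hom(V,B)=0$. So its only cohomology is a sheaf in degree one. That sheaf is a quotient of $\Ext(W,B)\otimes\cO_Y$, because $\cH$ is hereditary. The determinant of a globally generated coherent sheaf on a smooth variety is effective, so the first term is effective. The second is handled in the same way, using $\Ext(A,W)\otimes\cO_Y$.
\end{proof}

\begin{defn}
An \emph{obstruction} for $(V,Q)$ is an object $S\in\cH$ such that the composition map $\Hom(V,S)\otimes\Hom(S,Q)\to\Hom(V,Q)$ is injective and nonzero, and
\[
\hom(V,S)+\hom(S,Q)-\ext(S,S)>\rk S .
\]
\end{defn}

\begin{lem}\label{l:curve}
If a positive multiple of $K_Y+tH$ is effective for some rational $t<1+1/D$, then $(V,Q)$ has no obstruction.
\end{lem}
\begin{proof}
Suppose that $S$ is an obstruction, of rank $r$. Then $r\ge1$, since $S$ has a nonzero map to the bundle $Q$. Let $\xi\in\Ext(Q,V)$ be the class of $W$, and let
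\[
C=\{\psi\varphi:\varphi\in\Hom(V,S),\ \psi\in\Hom(S,Q),\ \psi^*\varphi_*\xi=0\}\subseteq\Hom(V,Q).
\]
This is the cone over a Segre variety cut by $\ext(S,S)$ linear equations. So $\dim C\ge r$. In particular $r\le D$.

We claim that each $\psi\varphi\in C$ is the velocity at $V$ of a map $\PP^1\to Y$ of $H$-degree at most $r$. Let $0\to S\xrightarrow{e}W^+\to Q\to0$ be the pushout of $W$ along $\varphi$, with its map $j\colon W\to W^+$. The equation $\psi^*\varphi_*\xi=0$ says that $\psi$ lifts to $f\colon S\to W^+$. For $u$ near $0\in\CC$, the map
\[
\Phi_u=(j,-e-uf)\colon W\oplus S\longrightarrow W^+
\]
is surjective, and its kernel embeds in $W$. This gives a rational curve $V_u$ in $Y$ with $V_0=V$. If $(v+uw,\varphi v+us)$ lies in the kernel to first order, then $jw=es+f\varphi v$. Hence $w$ maps to $\psi\varphi v$ in $Q$, and the velocity is $\psi\varphi$.

The Pl\"ucker vector~\eqref{e:pl} of this curve depends on $(u,x)\in\PP^1\times\PP^1$. It does not vanish identically for any $u$, and it has no zero with $u=0$. So it has finitely many zeros. The $H$-degree is therefore the degree of $u\mapsto(V_u)_x\in X$ for general $x$. The Pl\"ucker coordinates of $(V_u)_x$ are maximal minors of the fiber of $\Phi_u$, and only $r$ columns of that matrix involve $u$. This proves the claim.

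Since $V$ is very general, every nonconstant $\gamma\colon\PP^1\to Y$ with $\gamma(0)=V$ is free~\cite[II.3.11]{Kol}. Thus $\gamma^*T_Y=\bigoplus\cO(a_i)$ with all $a_i\ge0$ and some $a_i\ge2$, and $\gamma$ meets effective divisors nonnegatively. If $H\cdot\gamma\le r$, it follows that $\sum a_i\le t\,H\cdot\gamma<r+1$. So at most $r-1$ of the $a_i$ are positive.

First-order deformations of $\gamma$ fixing $\gamma(0)$ lie in $H^0(\gamma^*T_Y(-1))$. They change $\gamma'(0)$ only within the positive summands. Hence the velocities of all such $\gamma$ lie in countably many varieties of dimension at most $r-1$. This contradicts $\dim C\ge r$.
\end{proof}

\section{Inserting exceptional sheaves}\label{s:ins}
The remaining step is to produce the weights of Lemma~\ref{l:tolevel}.

\begin{prop}\label{p:split}
If $(V,Q)$ has no obstruction, then $\theta=\sigma+\tau$ for integer weights such that $\sigma\ge0$ on all quotients of $V$, $\tau\ge0$ on all subobjects of $Q$, and $0\le-\tau(\pt)\le k$.
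\end{prop}

We start from a very positive weight and lower it toward $\theta$, dividing it between two complementary subcategories. When an inequality is about to fail, we insert one exceptional object into one of the subcategories, without changing the current weights. Exceptional sequences are modified in a similar spirit in~\cite{DWcan}.

Let $\FF=\RR(\varepsilon)$, ordered so that $\varepsilon$ is a positive infinitesimal. Choose an injective weight $\rho_0\colon K_0(\cH)\to\RR$ that is positive on the finitely many classes of simple objects. Then $\rho=\rk+\varepsilon\rho_0$ is injective and is positive on every nonzero object. For $t\in\FF$ with $t\ge0$, put $\theta_t=\theta+t\rho$.

Suppose that $t>0$ and that $\theta_t$ vanishes on two nonzero objects $M,M'$. Then $\theta(M)$ and $\theta(M')$ are negative integers, and $\rho$ kills $\theta(M')[M]-\theta(M)[M']$. Hence
\begin{equation}\label{e:prop}
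[M]\text{ and }[M']\text{ are positive multiples of each other.}
\end{equation}

\subsection*{Splittings}
A full subcategory is \emph{wide} if it is closed under kernels, cokernels, and extensions. A \emph{splitting} is a pair $(\cA,\cB)$ of the following kind. The wide subcategory $\cA$ is generated by an exceptional sequence and is a length category, and
\[
\cB=\cA^\perp=\{B:\Hom(\cA,B)=\Ext(\cA,B)=0\}.
\]
The complexes with cohomology in $\cA$ form an admissible subcategory of $D^b(\cH)$~\cite{Bon}. Since $\cH$ is hereditary, $K_0(\cH)=K_0(\cA)\oplus K_0(\cB)$. Taking cohomology of the projection triangle of an object $M$ gives an exact sequence
\begin{equation}\label{e:five}
0\to B_1\to A_0\to M\to B_0\to A_1\to0,\qquad A_i\in\cA,\quad B_i\in\cB .
\end{equation}
Here $\Hom(\cdot,A_0)=\Hom(\cdot,M)$ on $\cA$, and $\Hom(B_0,\cdot)=\Hom(M,\cdot)$ on $\cB$.

The inclusion of $\cA$ also has a left adjoint, which sends a suitable sum of very negative line bundles to a projective generator. So $\cA$ is the category of representations of an acyclic quiver. Write $J_A$ for the injective hull in $\cA$ of a simple object $A$ of $\cA$.

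A splitting decomposes $\theta_t$ as $\sigma_t+\tau_t$, where
\[
\sigma_t(M)=\theta_t(B_0)-\theta_t(B_1),\qquad\tau_t(M)=\theta_t(A_0)-\theta_t(A_1).
\]
This is the unique decomposition in which $\sigma_t$ vanishes on $\cA$ and $\tau_t$ vanishes on $\cB$. The weights $\sigma_0,\tau_0$ are integral. Evaluating on $\cB$ and on the $J_A$ shows that
\[
\tau_t=-\langle\gamma_t,\cdot\rangle,\qquad\text{where }\gamma_t=-\sum_A\theta_t(J_A)[A].
\]

\begin{defn}
A splitting is \emph{feasible at $t$} if
\begin{itemize}
\item[(F1)] $\sigma_t\ge0$ on all quotients of $V$ and of objects of $\cA$;
\item[(F2)] $\tau_t\ge0$ on all subobjects of $Q$ and of objects of $\cB$;
\item[(F3)] $\theta_t\le0$ on the injective objects of $\cA$.
\end{itemize}
\end{defn}

Condition (F3) and the assumption $k\le l$ give
\begin{equation}\label{e:pt}
\tau_t(\pt)=-\rk\gamma_t\le0,\qquad\sigma_t(\pt)\ge t\rho(\pt).
\end{equation}
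The classes of the subobjects of a fixed object meet finitely many cosets of $\ZZ\,\pt$, and each such coset contains a largest one. Let $\Sigma'$ be the finite set of these largest classes for $Q$. Let $\Sigma$ be the finite set of classes $[V/K]$, where $[K]$ is such a largest class for $V$. By~\eqref{e:pt}, when (F3) holds, the conditions on $V$ and $Q$ need only be tested on $\Sigma$ and $\Sigma'$.

Fix a splitting that is feasible at some $t>0$. Define
\begin{align*}
\cU&=\{M:\sigma_t(M)=0\text{ and }\sigma_t\ge0\text{ on all quotients of }M\},\\
\cU'&=\{M:\tau_t(M)=0\text{ and }\tau_t\ge0\text{ on all subobjects of }M\},
\end{align*}
and $\cW=\cU\cap\cU'$. These are categories of semistable objects in the sense of King~\cite{King}, so they are wide. We have $\cA\subseteq\cU$ and $\cB\subseteq\cU'$. Since $\sigma_t(\pt)>0$, each coset of $\ZZ\,\pt$ contains at most one zero of $\sigma_t$. So $\cU$ and $\cW$ are length categories. By~\eqref{e:five},
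\begin{equation}\label{e:W}
M\in\cU\implies B_0,B_1\in\cW,\qquad M\in\cU'\implies A_0,A_1\in\cW .
\end{equation}
Since $\theta_t$ vanishes on $\cW$, \eqref{e:prop} shows that at most one of $\cW\cap\cA$ and $\cW\cap\cB$ is nonzero.

Let $V_0\subseteq V$ be minimal with $\sigma_t(V/V_0)=0$, and put $U=V/V_0\in\cU$. Every nonzero quotient of $V_0$ has $\sigma_t>0$, so $\Hom(V_0,\cU)=0$. Dually, let $U'\subseteq Q$ be maximal with $\tau_t(U')=0$. Then $U'\in\cU'$ and $\Hom(\cU',Q/U')=0$. We say that the splitting is \emph{separated at $t$} if
\[
\Hom(U,\cB)=\Hom(\cA,U')=0 .
\]

\begin{lem}\label{l:descend}
Suppose that a splitting is feasible and separated at $t>0$. Let $t'\ge0$ be least such that $\sigma_{t'}\ge0$ on $\Sigma$ and $\tau_{t'}\ge0$ on $\Sigma'$. Then $t'<t$, and the splitting is feasible on $[t',t]$.
\end{lem}
\begin{proof}
If $\Hom(M,\cB)=0$, then $B_0=0$, so $\sigma_t(M)=-\theta_t(B_1)$ weakly increases as $t$ decreases. This applies to all quotients of objects of $\cA$. It also applies to all quotients of $V$ with $\sigma_t=0$, since these are quotients of $U$. The dual statements hold for $\tau_t$. Condition (F3) persists because $\rho>0$. What remains is a finite set of linear inequalities, from $\Sigma$ and $\Sigma'$, that are strict at $t$.
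\end{proof}

\begin{lem}\label{l:insert}
Suppose that $(V,Q)$ has no obstruction. If some splitting is feasible at $t>0$, then some splitting is feasible and separated at $t$.
\end{lem}
\begin{proof}
Suppose that the given splitting is not separated.

\smallskip
\noindent\emph{Case 1: $\Hom(U,\cB)\ne0$.} Form~\eqref{e:five} for $M=U$. Then $0\ne B_0\in\cW\cap\cB$. So $\cW\cap\cA=0$, and $\cU'=\cB$ by~\eqref{e:W}. Let $S$ be a simple quotient of $B_0$ in $\cW$. We have
\[
\Hom(V,S)=\Hom(U,S)=\Hom(B_0,S)\ne0,\qquad\Hom(S,Q)=\Hom(S,U').
\]
As $S$ is simple in $\cW$, the map $B_0\to\Hom(B_0,S)^*\otimes S$ is surjective. Therefore composition gives an injection
\begin{equation}\label{e:inj}
\Hom(V,S)\otimes\Hom(S,Q)\hookrightarrow\Hom(B_0,U')=\Hom(U,U')\subseteq\Hom(V,Q).
\end{equation}

The kernel of $V\to B_0$ is an extension of a quotient of $A_0$ by $V_0$, so it has no nonzero map to $S$. The cokernel is $A_1$, and $\langle A_1,S\rangle=0$. Hence $\langle V,S\rangle\le\langle B_0,S\rangle$. If $\ext(S,S)\ge1$, then every composition factor $S'$ of $B_0$ in $\cW$ has $\langle S',S\rangle\le0$, and one of them is $S$. Thus
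\begin{equation}\label{e:imag}
\ext(S,S)\ge1\implies\langle V,S\rangle\le1-\ext(S,S)\le0 .
\end{equation}
Whether or not $\ext(S,S)$ vanishes, we get $\langle V,S\rangle\le\hom(V,S)-\ext(S,S)$. Since $\theta_t(S)=0$,
\[
\rk S<\langle V,S\rangle+\langle S,Q\rangle\le\hom(V,S)+\hom(S,Q)-\ext(S,S).
\]
But $S$ is not an obstruction, so~\eqref{e:inj} forces $\Hom(S,Q)=0$. Then $\langle V,S\rangle>0$, and $S$ is exceptional by~\eqref{e:imag}. By~\eqref{e:prop}, every simple object $S'$ of $\cW$ has $\langle S,S'\rangle>0$, and so $S'\cong S$. Hence $\cW$ consists of the direct sums of copies of $S$.

Insert $S$ into $\cA$, that is, let $\cA^+$ be the wide subcategory generated by $\cA$ and $S$. By~\eqref{e:five} and~\eqref{e:W}, $\cA^+=\cU$. So $\cA^+$ and $\cB^+=(\cA^+)^\perp\subseteq\cB$ form a splitting. The weight $\sigma_t$ vanishes on $\cA^+$, and $\tau_t$ vanishes on $\cB^+$. So the new splitting has the same weights at $t$, and hence the same $U$ and $U'$.

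Conditions (F1) and (F2) are clear. Condition (F3) holds because $\gamma_t$ is a nonnegative combination of objects of $\cA^+$. Since $U\in\cA^+$, we have $\Hom(U,\cB^+)=0$. A map from an object of $\cA^+$ to $U'\in\cB$ factors through a sum of copies of $S$, so it is zero. Thus the new splitting is separated.

\smallskip
\noindent\emph{Case 2: $\Hom(\cA,U')\ne0$.} Form~\eqref{e:five} for $M=U'$, and let $S$ be a simple subobject of $A_0$ in $\cW$. The dual of the argument above shows that $\cU=\cA$, that $\Hom(V,S)=0$, that $S$ is exceptional, and that $\cW$ consists of the sums of copies of $S$. Let
\[
\cA^-=\{A\in\cA:\Hom(A,S)=\Ext(A,S)=0\}.
\]
This category is generated by an exceptional sequence, and together with $S$ it generates $\cA$~\cite{CB}. Its orthogonal $\cB^-$ is generated by $\cB$ and $S$, so $\cB^-=\cU'$. Dually to Case 1, the splitting $(\cA^-,\cB^-)$ has the same weights at $t$, satisfies (F1) and (F2), and is separated.

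It remains to check (F3). Let $J$ be injective in $\cA^-$, and embed it in an injective object $I$ of $\cA$. Form~\eqref{e:five} for $I$ with respect to the new splitting. All of its terms lie in $\cA$. The image of $I$ in $B_0$ is injective in $\cA$, so $A_1$ is a summand of $B_0$, and hence $A_1=0$. The embedding of $J$ lifts to $A_0$, so $A_0=J\oplus J'$. The cokernel $\bar I$ of $J'\to I$ is injective in $\cA$. Using (F3) for $\cA$ and (F2) for $\cB^-$, we get
\[
0\ge\tau_t(\bar I)=\tau_t(J)+\tau_t(J'\cap B_1)\ge\tau_t(J)=\theta_t(J).\qedhere
\]
\end{proof}

The last lemma shows that the insertions cannot go on forever.

\begin{lem}\label{l:finite}
Suppose that a splitting is feasible on $[t_0,t_1]$, where $0\le t_0<t_1$. Then every simple object of $\cA$ has its class in $\Sigma-\Sigma$, and $\rk\gamma_{t_0}\le k$.
\end{lem}
\begin{proof}
For all but countably many $t\in(t_0,t_1)$, the weight $\theta_t$ vanishes on no nonzero object. Fix such a $t$. Then $\cW=0$, so $U\in\cU=\cA$. Let $A$ be simple in $\cA$, and let $J=J_A$. By (F3) at $t_1$, we have $\tau_t(J)=\theta_t(J)<0$.

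By~\eqref{e:pt}, $\tau_t$ attains a minimum on the subobjects of $J$. Let $J_1$ be a minimizer of least rank. The kernel of a nonzero map $J_1\to Q$ would be a minimizer of smaller rank, by (F2). So $\Hom(J_1,Q)=0$. Also $\sigma_t(J_1)\le0$ by (F1). Therefore
\[
0<-\theta_t(J)\le-\tau_t(J_1)\le-\theta_t(J_1)\le\hom(V,J_1)\le\hom(V,J)=\hom(U,J).
\]
The last number is the multiplicity of $A$ in a composition series of $U$ in $\cA$. So $A$ occurs in that series, and $[A]$ is a difference of classes of quotients of $V$ with $\sigma_t=0$. Such classes lie in $\Sigma$, because $\sigma_t(\pt)>0$.

The same inequality gives $\rk\gamma_t\le\rk U\le k$. Since $\rk\gamma_t$ is an affine function of $t$, this bound holds at $t_0$ as well.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:split}]
The splitting $(0,\cH)$ is feasible for large $t\in\FF$. As long as $t>0$, apply Lemma~\ref{l:insert} and then Lemma~\ref{l:descend}, and replace $t$ by $t'$. The successive values of $t'$ strictly decrease. Each of them depends only on the sublattice $K_0(\cA)$, since $K_0(\cB)$ is its orthogonal under the Euler form. By Lemma~\ref{l:finite}, only finitely many such sublattices occur. So we reach a splitting that is feasible at $0$. Take $\sigma=\sigma_0$ and $\tau=\tau_0$. The bounds on $\tau(\pt)$ follow from~\eqref{e:pt} and Lemma~\ref{l:finite}.
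\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:adjoint}]
Clearly (1) implies (2), and (3) implies (4).

Assume (2). By Lemma~\ref{l:curve}, Proposition~\ref{p:split}, and Lemma~\ref{l:tolevel}, there is an integer level triple with $h(\alpha)\ge0$ and $h(\beta)\ge n-1$. This proves (3). Lemma~\ref{l:section} with $N=1$, $a=0$, and $b=n-1$ proves (1).

Assume (4). The level triples of a given period form a rational polyhedron, and $h$ is continuous. So some rational level triple has $h(\alpha)+h(\beta)>n-1-1/D$. Lemma~\ref{l:section} with $a=h(\alpha)$ and $b=h(\beta)$ proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Combine Proposition~\ref{p:N}(a) with Theorem~\ref{t:adjoint}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
Part (a) follows from Proposition~\ref{p:N}(b) and Theorem~\ref{t:adjoint}, since $Z$ is the image of $\cK$. For (b), a level function for a shape is also one for every larger shape. So the level index weakly increases as $\nu[d]$ shrinks. On the other hand, $\cY$ and $Z$ grow with $\nu[d]$, so the condition $Z=\Fl^3$ passes to larger shapes.
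\end{proof}

\section{Deciding nonvanishing}\label{s:alg}
Listing all Horn data would take too long. We instead approximate Horn values by rank computations and use the gap in Theorem~\ref{t:adjoint}.

\begin{lem}\label{l:oracle}
Let $\alpha$ be a rational triple as in the definition of the Horn value, of size at most $n$, with $\delta\in\{0,\dots,n\}$. Suppose that its entries in one period are bounded by a polynomial in $n+d$. Then $h(\alpha)$ can be computed to within $4/N$, with exponentially small probability of error, in time polynomial in $n+d+N$ and the bit size of $\alpha$.
\end{lem}
\begin{proof}
The case $\delta=0$ is trivial. Otherwise replace $\alpha$ by $\lfloor N\alpha\rfloor$, whose Horn value is within $3$ of $Nh(\alpha)$. It suffices to test $h(\lfloor N\alpha\rfloor)\ge a$ for polynomially many integers $a$. Construct the classes of $V$ and $B$ as in Lemma~\ref{l:fromlevel}. The inequality says that $\langle M,B\rangle\le0$ for all quotient bundles $M$ of $V$. By Lemma~\ref{l:sch}, this implies $\Hom(V,B)=0$ for a general pair. The converse is clear, since $\Hom(M,B)\subseteq\Hom(V,B)$.

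The underlying vector bundles of a general pair are evenly split, with polynomially bounded ranks and degrees. Describe the flags of $V$ by bases of vectors and those of $B$ by bases of covectors. Then $\Hom(V,B)$ is the kernel of a matrix of polynomial size whose entries are bilinear in these coordinates. Its generic rank is found by random substitution, by the Schwartz--Zippel lemma.
\end{proof}

We also use the following consequence of~\cite{LSV}. The maximum of a concave Lipschitz function on a cube can be found to within $\eta$ by a bounded-error randomized algorithm that uses only approximate function values. The running time, the number of evaluations, and the inverse of their required accuracy are polynomial in the dimension, the side length, the Lipschitz constant, and $1/\eta$.

\begin{proof}[Proof of Theorem~\ref{t:alg}]
Fix $m\in\{l,\dots,n\}$. Given $y\in\RR^{3k}$, extend it by $y^s_{i+k}=y^s_i-(m-k)$ and put
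\[
\alpha^s_i(y)=\min_{i'\le i}y^s_{i'},\qquad\beta^s_j(y)=\min_{i:\ \lambda^s_i<j}\big(\lambda^s_i+i-1-y^s_i\big).
\]
Each minimum is attained within one period, and the result is a level triple. The function $\Phi_m(y)=h(\alpha(y))+h(\beta(y))$ is concave and $6$-Lipschitz.

Conversely, take any level triple of period $m$. Adding a constant to $\alpha^s$ and subtracting it from $\beta^s$ does not change $h(\alpha)+h(\beta)$, so we may assume that $\alpha^s_k=0$. Then $y=\alpha$ lies in $[0,n]^{3k}$ and satisfies $\alpha(y)=\alpha$ and $\beta(y)\ge\beta$. Hence
\[
\lev(\lambda,\mu,\nu[d])=\max_{l\le m\le n}\ \max_{y\in[0,n]^{3k}}\Phi_m(y).
\]
By Lemma~\ref{l:oracle} and~\cite{LSV}, we can compute this number to within $1/(3D)$. By Theorem~\ref{t:adjoint}, that decides whether it is at least $n-1$. Theorem~\ref{t:main} then decides whether $N_{\lambda\mu}^{\nu,d}=0$.

For $\overline N{}_{\lambda\mu}^{\nu,d}$ we must also decide whether $Z=\Fl^3$. We have
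\[
\dim\cY-\dim Z=\hom(V,Q),\qquad\dim\cY-\dim\Fl^3=\langle V,Q\rangle .
\]
So $Z=\Fl^3$ if and only if $\hom(V,Q)=\langle V,Q\rangle$ for a general pair. This is one more generic rank computation.
\end{proof}

\begin{rem}
Our algorithm is randomized, and it measures the input by $n+d$. We do not obtain a deterministic algorithm, or a polynomial bound for partitions written in binary.
\end{rem}

\end{document}
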